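\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ci}{\mathbb S}
\newcommand{\RP}{\mathbb{RP}^1}
\newcommand{\Hn}{\mathcal H_d(S)}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\EE}{\mathcal E}
\newcommand{\dd}{{\rm d}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\arc}[1]{\mathopen]#1\mathclose[}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ent}{Ent}

\title[Liouville volume rigidity]{Liouville volume rigidity for Hitchin representations in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

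\section{Introduction}

The Liouville current of a hyperbolic structure on a closed surface $S$ has self-intersection $\pi^2|\chi(S)|$, whatever the structure (Bonahon \cite{bonahon}). Bridgeman, Canary, Labourie and Sambarino \cite{BCLS} extended this current to Hitchin representations and drew two things from it: a pressure metric, and a rigidity theorem for its self-intersection, which is no longer constant. Sambarino \cite{sambarino} has since classified the degenerations of all the pressure forms on the Hitchin component of $\PSL(d,\R)$.

In this paper, we take up the rigidity theorem. We find the minimum of the self-intersection in every dimension and for every dominant weight, and show that only Fuchsian representations attain it.

We first fix some notation. Let $S$ be a closed oriented surface of genus at least $2$. Composing the holonomy of a hyperbolic structure $\Sigma$ on $S$ with the irreducible representation $\PSL(2,\R)\to\PSL(d,\R)$ gives the {\em $d$-Fuchsian} representation of $\Sigma$. The deformations of these are the {\em Hitchin representations}, and their conjugacy classes form the Hitchin component $\Hn$. Labourie \cite{labourie-anosov} associates to $\rho\in\Hn$ an equivariant curve of flags $(\xi^1,\ldots,\xi^{d-1})$ on $\partial_\infty\pi_1(S)$. For $1\le k\le d-1$, there is a geodesic current $\omega^k_\rho$ such that, for $(x,y,a,b)$ in cyclic order,
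$$
\omega^k_\rho([x,y]\times[a,b])=\frac12\log\left|\frac{\big(\xi^k(x)\wedge\xi^{d-k}(a)\big)\big(\xi^k(y)\wedge\xi^{d-k}(b)\big)}{\big(\xi^k(x)\wedge\xi^{d-k}(b)\big)\big(\xi^k(y)\wedge\xi^{d-k}(a)\big)}\right|.
$$
The current $\omega_\rho=\omega^1_\rho$ is the {\em Liouville current} of \cite{labourie-cross,BCLS}, and the symmetrizations of the $\omega^k_\rho$ are the currents of Martone and Zhang \cite{martone-zhang}. The {\em Liouville volume} of $\rho$ is $\vol_{\mathsf L}(\rho)=i(\omega_\rho,\omega_\rho)$, where $i$ is Bonahon's intersection.

Theorem 1.4 of \cite{BCLS} compares the volumes of two representations when the Hilbert length spectrum of one dominates that of the other. Tholozan \cite{tholozan} proved that every representation in $\mathcal H_3(S)$ dominates a Fuchsian one, and the two results together give a sharp bound.

\begin{theorem}{\rm (Bridgeman--Canary--Labourie--Sambarino \cite[Cor. 1.5]{BCLS})}
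The minimum of $\vol_{\mathsf L}$ on $\mathcal H_3(S)$ is $4\pi^2|\chi(S)|$, and it is attained exactly on the Fuchsian locus.
\end{theorem}

Domination fails in higher dimensions, and the question which closes \cite[Sec. 5]{BCLS} asks whether the conclusion survives. We know of no $d>3$ for which this had been decided. We show that it survives for all $d$.

\begin{theorem}\label{main}
If $d\ge2$ and $\rho\in\Hn$, then
$$\vol_{\mathsf L}(\rho)\ge (d-1)^2\pi^2|\chi(S)|,$$
with equality if and only if $\rho$ is $d$-Fuchsian.
\end{theorem}

This is a special case of an inequality in which one may combine arbitrary fundamental weights, representations and dimensions.

\begin{theorem}\label{general}
For $j$ in a non-empty finite set, let $\rho_j\in\mathcal H_{d_j}(S)$, $1\le k_j\le d_j-1$ and $r_j>0$. If $\omega=\sum_j r_j\,\omega^{k_j}_{\rho_j}$, then
$$i(\omega,\omega)\ge\Big(\sum_j r_j\,k_j(d_j-k_j)\Big)^2\pi^2|\chi(S)|.$$
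Equality holds if and only if there is a hyperbolic structure $\Sigma$ such that each $\rho_j$ is the $d_j$-Fuchsian representation of $\Sigma$.
\end{theorem}

Taking all the $\rho_j$ equal, we see that the volume attached to any non-zero dominant weight is minimal exactly on the Fuchsian locus.

The proof does not compare $\rho$ with a Fuchsian representation. A current associates to each ideal triangle a plane region with three tentacles, and its self-intersection is proportional to the mean area of this region. Using the whole flag curve, we cut the region of $\omega^k_\rho$ into $(d-k)^2$ regions of the same kind. An isoperimetric inequality bounds the area of each piece below in terms of an entropy. The total entropy of the pieces may be smaller than in the Fuchsian case. However, the contragredient representation provides a second way to cut, into $k^2$ pieces, and a dilogarithm identity shows that the two totals cannot both be too small.

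Several of the tools are borrowed. The area is a form of the Bott--Thurston cocycle \cite{bott}. For a hyperbolic structure the region is the amoeba of a line, whose area $\pi^2/2$ is computed by Passare \cite{passare}; see Mikhalkin \cite{mikhalkin} for such logarithmic areas in general. Averaging over all ideal triangles is the smearing technique of Gromov and Thurston \cite[Ch. 6]{thurston}. The triangular lattice and the determinants attached to it come from Fock and Goncharov \cite{FG}, and our dilogarithm identity is in the spirit of those for $Y$-systems \cite{FS}. The isoperimetric inequality is the variational principle behind the limit shape of integer partitions \cite{vershik,DVZ}. For related estimates, see Adeboye--Cooper \cite{AC} and Flamm--Martone \cite{FM} on areas of convex projective surfaces, and Torkaman \cite{torkaman} on the entropy and self-intersection of geodesic currents.

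\section{Background}

Sections \ref{triples} and \ref{currents} set up our conventions for ideal triangles and geodesic currents. In Section \ref{frenet} we extract from the Frenet property the functions with which we will work.

\subsection{Ideal triangles}\label{triples}

We fix an auxiliary hyperbolic structure on $S$. Then $\Gamma=\pi_1(S)$ is a cocompact lattice in $\PSL(2,\R)$ and $\Ci=\partial_\infty\Gamma$ is the oriented circle $\RP$. We write $[a,b]$ and $\arc{a,b}$ for the closed and open positive arcs from $a$ to $b$.

The group $\PSL(2,\R)$ acts simply transitively on the space $\mathcal T$ of positively ordered triples $t=(a,b,c)$. Let $m$ be the Haar measure on $\mathcal T$ which gives $\mathcal T/\Gamma$ mass one, and let $\av F$ be the integral over $\mathcal T/\Gamma$ of a $\Gamma$-invariant function $F$. The maps
$$\tau(a,b,c)=(b,c,a)\qquad\text{and}\qquad\sigma(a,b,c)=(b,a,c^*),$$
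where $c^*$ is the reflection of $c$ in the geodesic $ab$, commute with $\PSL(2,\R)$. They are right translations, so they preserve $m$.

\subsection{Geodesic currents}\label{currents}

We follow the conventions of \cite[Sec. 2.3]{BCLS}. Geodesic currents are $\Gamma$-invariant Radon measures on the space of ordered pairs of distinct points of $\Ci$, and $i(\mu,\nu)$ is the $\mu\otimes\nu$-measure of the set of pairs of crossing geodesics, taken modulo $\Gamma$. If $\iota(x,y)=(y,x)$, then $i(\iota_*\mu,\nu)=i(\mu,\nu)$. So a current and its symmetrization have the same self-intersection.

The current $\omega_\Sigma$ of a hyperbolic structure $\Sigma$ is $\frac12\frac{\dd x\,\dd y}{(x-y)^2}$ in the projective coordinate defined by $\Sigma$. It is ergodic, it determines $\Sigma$, and \cite[Prop. 15]{bonahon}
\begin{equation}\label{bon}
i(\omega_\Sigma,\omega_\Sigma)=\pi^2|\chi(S)|.
\end{equation}

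\subsection{Frenet curves and potentials}\label{frenet}

Let $a\ne b$ be points of $\Ci$. An {\em $(a,b)$-potential} is a continuous function $G$ on $\Ci\setminus\{a,b\}$ which increases strictly from $-\infty$ to $+\infty$ along both arcs from $a$ to $b$. The model is $g_{ab}(y)=\log|(y-a)/(y-b)|$, which is well defined up to an additive constant. We say that $G$ is {\em $(C,\alpha)$-tame}, where $0<\alpha\le1$, if, writing $s=|g_{ab}(x)-g_{ab}(y)|$,
\begin{enumerate}
\item $|G(x)-G(y)|\le C(1+s)$ for all $x,y$, and
\item $|G(x)-G(y)|\le Cs^\alpha$ if $s\le1$ and $x,y$ lie on the same arc.
\end{enumerate}

A {\em divisor} of degree $n$ is an unordered $n$-tuple of points of $\Ci$, written $Z=\sum n_ix_i$ with the $x_i$ distinct. The divisors of degree $n$ form a compact space. We put $\xi(Z)=\sum\xi^{n_i}(x_i)$, with $\xi^d=\R^d$. The Frenet property may be stated as follows.

\begin{theorem}{\rm (Labourie \cite[Thm. 1.4]{labourie-anosov})}
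If $\rho\in\Hn$ and $Z$ has degree $n\le d$, then $\xi(Z)$ has dimension $n$ and depends continuously on $Z$.
\end{theorem}

For each $x\in\Ci$, choose a basis $(e_i(x))$ of $\R^d$, of determinant $\pm1$, whose first $n$ vectors span $\xi^n(x)$ for every $n$. No continuity is required. If $Z=\sum n_ix_i$ has degree $d$, we set
$$D(Z)=\log\Big|\bigwedge_i e_1(x_i)\wedge\cdots\wedge e_{n_i}(x_i)\Big|.$$
If $Z$ has degree $d-2$, the map $p_Z(x)=\xi(Z+x)/\xi(Z)$ from $\Ci$ to the projective line $\mathbb P(\R^d/\xi(Z))$ is continuous and injective, so it is a homeomorphism. For $a\neq b$ and $x,y\notin\{a,b\}$, let
$$\beta_Z(a,b;x,y)=\log\left|\frac{(p_Z(x)-p_Z(a))(p_Z(y)-p_Z(b))}{(p_Z(x)-p_Z(b))(p_Z(y)-p_Z(a))}\right|.$$
This function is $\Gamma$-invariant and continuous in all its variables, including $Z$. If $x$ has multiplicity $n$ in $Z$, then $p_Z(x)$ is spanned by the image of $e_{n+1}(x)$. Hence
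\begin{equation}\label{beta}
\beta_Z(a,b;x,y)=D(Z+x+a)-D(Z+x+b)-D(Z+y+a)+D(Z+y+b),
\end{equation}
even when some of the four points lie in the support of $Z$.

\begin{lemma}\label{potential}
If $1\le k\le d-1$, $Z$ has degree $d-k-1$ and $a\ne b$, then
$$G(y)=D(Z+ky+a)-D(Z+ky+b)$$
is an $(a,b)$-potential. It is tame with constants depending only on $\rho$, and
\begin{equation}\label{telescope}
G(x)-G(y)=\sum_{j=0}^{k-1}\beta_{Z+jx+(k-1-j)y}(a,b;x,y).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{beta}, the sum in \eqref{telescope} telescopes to $G(x)-G(y)$. So $G$ is continuous. If $x$ and $y$ lie on the same arc, every term has the sign of $g_{ab}(x)-g_{ab}(y)$. The group $\Gamma$ acts cocompactly on the quadruples with a given cross ratio, so the terms are bounded away from $0$ when this difference is $1$. Thus $G$ is a potential.

The same compactness, applied to harmonic quadruples, shows that the maps $p_{Z'}$, for $Z'$ of degree $d-2$, are uniformly quasisymmetric. Normalize the source and target of $p_{Z'}$ so that $(a,b,y)$ and its image are $(0,\infty,1)$. We obtain a uniformly quasisymmetric homeomorphism $h$ of $\R$ fixing $0$ and $1$, with $\beta_{Z'}(a,b;x,y)=\log|h(x)|$. Such maps are uniformly H\"older on compact sets and satisfy $|\log|h(x)||\le C(1+|\log|x||)$, see \cite{BA}. This gives tameness.
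\end{proof}

\section{An isoperimetric inequality}

We now define the area and the entropy of a triangle of potentials, compare them, and express the area as a limit of line integrals.

\subsection{Area and entropy}

For $u,v\ge0$, let
$$H(u,v)=(u+v)\log(u+v)-u\log u-v\log v.$$
This function is non-negative, homogeneous of degree one and superadditive. If $0<q<1$, then
\begin{equation}\label{gibbs}
H(u,v)\le-u\log q-v\log(1-q),\quad\text{with equality iff }(1-q)u=qv.
\end{equation}
By homogeneity, $H$ may be applied to a pair of positive measures, by taking densities with respect to any measure which dominates both.

A {\em triangle} over $t=(a,b,c)$ is a triple $T=(G_1,G_2,G_3)$ of tame potentials, of types $(a,b)$, $(b,c)$ and $(c,a)$, with $G_1+G_2+G_3=0$. We call the $G_i$ its {\em sides}. Along $\arc{c,a}$, the function $X=G_1(c)-G_1$ increases from $0$ to $\infty$ and $Y=G_2-G_2(a)$ decreases from $\infty$ to $0$. We call $(X,Y)$ the {\em corner} of $T$ over $\arc{c,a}$. Its area and entropy are
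$$A=\int_{\arc{c,a}}Y\,\dd X\qquad\text{and}\qquad E=\int_{\arc{c,a}}H(\dd X,-\dd Y).$$
The other two corners are defined by cyclic permutation. We set
$$\Area(T)=\sum_{\text{corners}}A+\frac{\kappa^2}{2}\qquad\text{and}\qquad\Ent(T)=\sum_{\text{corners}}E,$$
where $\kappa=G_1(c)+G_2(a)+G_3(b)$. These quantities depend only on the increments of the sides. They are finite by Proposition \ref{isoperimetric} and Lemma \ref{truncation} below.

A potential $G$ and a number $\lambda>0$ determine a homeomorphism $\pm e^{G/\lambda}:\Ci\to\RP$, where opposite signs are used on the two arcs. Its class modulo projective transformations is the {\em coordinate of $G$ at scale $\lambda$}. A triangle is {\em round of scale $\lambda$} if its three sides have the same coordinate at scale $\lambda$.

\begin{proposition}\label{isoperimetric}
If $T$ is a triangle and $\lambda>0$, then
$$\Area(T)\ge\lambda\Ent(T)-\frac{\pi^2\lambda^2}{2}.$$
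If equality holds, then $T$ is round of scale $\lambda$.
\end{proposition}

\begin{proof}
In each corner, apply \eqref{gibbs} with $q=e^{-Y/\lambda}$:
$$E\le\frac1\lambda\int Y\,\dd X-\int_0^\infty\log(1-e^{-Y/\lambda})\,\dd Y=\frac A\lambda+\frac{\pi^2\lambda}6.$$
Summing over the corners gives the inequality.

If equality holds, then $\kappa=0$, and in each corner $(1-q)\dd X=-q\,\dd Y=\lambda\,\dd q$. This integrates to $e^{-X/\lambda}+e^{-Y/\lambda}=1$. Since $\kappa=0$, we may assume that $G_1(c)=G_2(a)=G_3(b)=0$. The functions $z_i=e^{G_i/\lambda}$ have product $1$ and satisfy
$$z_1+z_2^{-1}=1\text{ on }\arc{c,a},\quad z_2+z_3^{-1}=1\text{ on }\arc{a,b},\quad z_3+z_1^{-1}=1\text{ on }\arc{b,c}.$$
Let $p=-z_1$ on $\arc{a,b}$ and $p=z_1$ elsewhere. On all three arcs we find $z_2=1/|1-p|$ and $z_3=|1-p|/|p|$, so $T$ is round.
\end{proof}

\subsection{Truncation}

Let $K\subset\Ci$ be a finite union of disjoint closed arcs, and let $F$ and $G$ be continuous functions of bounded variation on $K$. Follow the plane curve $(F,G)$ along $K$ in the positive direction, and cross each gap of $K$ by a straight segment. We write $[F,G]_K=\oint F\,\dd G$ for the signed area of the resulting closed curve. This pairing is bilinear and antisymmetric, and it vanishes when $F$ is constant.

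For $t=(a,b,c)$ and large $R$, let
$$K_R(t)=\{y:|g_{ab}(y)-g_{ab}(c)|\le\log R\},\qquad L_R(t)=K_R(t)\cap K_R(\tau t)\cap K_R(\tau^2t).$$
Notice that $K_R(\sigma t)=K_R(t)$ and $L_R(\tau t)=L_R(t)$. If $t=(\infty,0,1)$, then $K_R(t)=\{1/R\le|y|\le R\}$, and the gap of $L_R(t)$ around $\infty$ has endpoints $R$ and $1-R$. In general, $K_R(t)\setminus L_R(t)$ consists of three intervals: one adjacent to each gap of $K_R(t)$, and one around $c$. On each of them $g_{ab}$ varies by $O(1/R)$.

\begin{lemma}\label{truncation}
If the sides of $T$ are $(C,\alpha)$-tame, then $\Area(T)=O(1)$ and
$$[G_1,G_2]_{L_R(t)}=\Area(T)+O(R^{-\alpha}),$$
with constants depending only on $C$ and $\alpha$.
\end{lemma}

\begin{proof}
We may take $t=(\infty,0,1)$. By tameness, $G_2(y)-G_2(a)=O(|y|^{-\alpha})$ as $y\to a$, and $G_1$ varies by $O(1)$ on each interval $\pm[2^j,2^{j+1}]$. So the tentacle of either corner at $a$ has area $O(R^{-\alpha})$ beyond the cutoff. Since $[G_1,G_2]_K=[G_2,G_3]_K=[G_3,G_1]_K$, the three vertices play the same role, here and below. Tameness also bounds $\kappa$ and the remaining parts of the corners, so $\Area(T)=O(1)$.

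The curve $(G_1,G_2)$ is asymptotic at $a$, $b$ and $c$ to the lines $G_2=G_2(a)$, $G_3=G_3(b)$ and $G_1=G_1(c)$. The corners over $\arc{c,a}$, $\arc{a,b}$ and $\arc{b,c}$ have their apexes at the pairwise intersections of these lines, namely
$$P=(G_1(c),G_2(a)),\qquad P-(\kappa,0),\qquad P-(0,\kappa).$$
Each closing segment has length $O(1)$ and lies within $O(R^{-\alpha})$ of an asymptote. Replace it by the path which steps onto the asymptote, runs along it to the apex of the preceding corner, then to the apex of the following corner, and then runs back out. This changes the signed area by $O(R^{-\alpha})$. The new curve is the sum of the boundaries of the three truncated corners and of the triangle of apexes. All four are positively oriented, and the last has area $\kappa^2/2$.
\end{proof}

\section{Subdivisions and intersection numbers}

In Section \ref{subdivisions} we formalize the cutting of a triangle into smaller ones. We then relate areas to intersection numbers (in Section \ref{intersection}) and show that, on average, area and entropy can be computed from the pieces (in Section \ref{additivity}).

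\subsection{Basic definitions}\label{subdivisions}

A {\em subdivision of order $n\ge1$} is a family $f=(f_V)$ of functions on $\Ci$, indexed by the divisors $V$ of degree $n$ supported on at most three points, with the following properties.
\begin{enumerate}
\item If $a\ne b$ and $Z+a+b$ is supported on at most three points, where $Z$ has degree $n-1$, then $f_{Z+a}-f_{Z+b}$ restricts to an $(a,b)$-potential.
\item These potentials are uniformly tame. Their increments $G(x)-G(y)$ are $\Gamma$-invariant and, for fixed multiplicities, depend continuously on $x$, $y$ and the distinct points of the support.
\end{enumerate}
The function $W_{ab}=f_{na}-f_{nb}$ is a sum of $n$ such potentials. The formula
$$\omega_f([x,y]\times[a,b])=\tfrac12\big(W_{ab}(x)-W_{ab}(y)\big),$$
for $(x,y,a,b)$ in cyclic order, is positive, continuous and additive in each factor. So it defines a geodesic current $\omega_f$, which gives no mass to the geodesics with a prescribed endpoint.

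Fix $t=(a,b,c)$. The {\em large triangle} of $f$ over $t$ is $W=(W_{ab},W_{bc},W_{ca})$. The divisors of degree $n$ supported in $\{a,b,c\}$ are the vertices of the standard tiling of an equilateral triangle by $n^2$ smaller ones, and each tile gives a {\em small triangle}. There are $\binom{n+1}2$ {\em upward} triangles
$$(f_{Z+a}-f_{Z+b},\ f_{Z+b}-f_{Z+c},\ f_{Z+c}-f_{Z+a}),\qquad\deg Z=n-1,$$
and $\binom n2$ {\em downward} triangles
$$(f_{Z+c+a}-f_{Z+c+b},\ f_{Z+a+b}-f_{Z+a+c},\ f_{Z+b+c}-f_{Z+b+a}),\qquad\deg Z=n-2.$$
Their areas and entropies are bounded $\Gamma$-invariant functions of $t$. They are Borel, being limits of Riemann sums. The {\em entropy of $f$} is
$$\EE(f)=\frac1{n\pi^2}\Big\langle\sum_{T\text{ small}}\Ent(T)\Big\rangle.$$

Subdivisions of the same order may be added and multiplied by positive numbers. Since $H$ is homogeneous and superadditive,
\begin{equation}\label{super}
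\EE(rf+r'f')\ge r\EE(f)+r'\EE(f').
\end{equation}
A subdivision of order $n$ may also be {\em refined} to one of order $Nn$, by interpolating $V\mapsto f_V$ affinely on each tile. This replaces each small triangle $T$ by $N^2$ copies of $T/N$, so it changes neither $W$ nor $\EE(f)$.

\subsection{Intersection as a mean area}\label{intersection}

We say that $f$ is {\em symmetric} if $f_{na}(y)=f_{ny}(a)$ whenever $a\ne y$. In this case $\iota_*\omega_f=\omega_f$, and the large triangle has $\kappa=0$.

\begin{proposition}\label{mean area}
If $f$ is symmetric, then $i(\omega_f,\omega_f)=2|\chi(S)|\av{\Area(W)}$.
\end{proposition}

\begin{proof}
Write $\omega=\omega_f$ and let $A$ be the area of the corner of $W$ over $\arc{c,a}$, so that $\av{\Area(W)}=3\av A$. Let $\mathcal Q$ be the space of positively ordered quadruples $(x_1,x_2,x_3,x_4)$, with the measure $\nu=\omega(\dd x_1,\dd x_3)\,\omega(\dd x_2,\dd x_4)$. Then $\nu(\mathcal Q/\Gamma)=\frac12i(\omega,\omega)$, and $\nu$ is invariant under cyclic permutations because $\omega$ is symmetric.

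Since $X(y)=2\omega([c,y]\times[a,b])$ and $Y(y)=2\omega([y,a]\times[b,c])$,
$$A=4\,\nu\{(c,x_1,x_2,a,x_3,b,x_4)\text{ is in cyclic order}\}.$$
Fubini's theorem on $(\mathcal T\times\mathcal Q)/\Gamma$ gives $\av A=4\int_{\mathcal Q/\Gamma}w\,\dd\nu$, where
$$w=m\big(\arc{x_2,x_3}\times\arc{x_3,x_4}\times\arc{x_4,x_1}\big).$$
Averaging over the four cyclic permutations, we obtain
$$\av{\Area(W)}=\int_{\mathcal Q/\Gamma}m(B)\,\dd\nu,$$
where $B\subset\mathcal T$ is the set of triples whose entries lie in three different components of $\Ci\setminus\{x_1,\ldots,x_4\}$.

We claim that $m(B)$ does not depend on the $x_i$. Let $\mathcal F$ be the Farey tessellation. The group $\PSL(2,\mathbb Z)$ acts simply transitively on the positively ordered vertex triples of its triangles. So $m(B)$ is the integral, over $g\in\PSL(2,\R)/\PSL(2,\mathbb Z)$, of the number of such triples of $g\mathcal F$ which lie in $B$. For almost every $g$, the $x_i$ are not vertices of $g\mathcal F$, and they define four ends of the dual trivalent tree. A triangle has its vertices in three different components exactly when it is a branch point of the subtree spanned by these ends. There are two branch points, so the integrand equals $6$. This proves the claim.

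Thus $\av{\Area(W)}$ is a fixed multiple of $i(\omega,\omega)$. To find the multiple, take the subdivision of order one given by $f_a(y)=\log|a\wedge y|$, where points of $\RP$ are represented by unit vectors. Its current is that of the auxiliary hyperbolic structure. Its corners satisfy $e^{-X}+e^{-Y}=1$, so each has area $\pi^2/6$. We conclude by \eqref{bon}.
\end{proof}

\subsection{Additivity}\label{additivity}

\begin{proposition}\label{additive}
If $f$ is a subdivision, then
\begin{align*}
\av{\Area(W)}&=\Big\langle\sum_{T\text{ upward}}\Area(T)+\sum_{T\text{ downward}}\Area(T)\Big\rangle,\\
\av{\Ent(W)}&=\Big\langle\sum_{T\text{ upward}}\Ent(T)-\sum_{T\text{ downward}}\Ent(T)\Big\rangle.
\end{align*}
\end{proposition}

\begin{proof}
In both cases we show that the truncated integrands differ by a sum of three edge terms, which are odd under $\sigma$. Write $L=L_R(t)$, and let
$$P_j=f_{(n-j+1)a+(j-1)b}-f_{(n-j)a+jb}\qquad(1\le j\le n)$$
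be the potentials along the edge $ab$. Exchanging $a$ and $b$ replaces $P_j$ by $-P_{n+1-j}$.

We begin with the area. After subtracting $f_{na}$ from all the $f_V$, they are continuous and of bounded variation on $L$. If a tile has vertices $V_1,V_2,V_3$ in positive order, then its small triangle satisfies
$$[G_1,G_2]_L=[f_{V_1},f_{V_2}]_L+[f_{V_2},f_{V_3}]_L+[f_{V_3},f_{V_1}]_L.$$
This holds for both kinds of tile, since the left side is unchanged when $G_1$ and $G_2$ both change sign. When we sum over the tiles, the interior edges cancel, and we find
$$\sum_{T\text{ small}}[G_1,G_2]_L-[W_{ab},W_{bc}]_L=\Theta_{ab}(L)+\Theta_{bc}(L)+\Theta_{ca}(L),$$
where $\Theta_{ab}(K)=\sum_{i<j}[P_i,P_j]_K$. Since $\Theta_{ba}=-\Theta_{ab}$, the bounded $\Gamma$-invariant function $t\mapsto\Theta_{ab}(K_R(t))$ is odd under $\sigma$. So it has mean zero.

Next, $\Theta_{ab}(L)-\Theta_{ab}(K_R(t))=O(R^{-\alpha})$ uniformly in $t$. Indeed, each $P_j$ varies by $O(R^{-\alpha})$ on each interval of $K_R(t)\setminus L$, and the closing segments have length $O(1)$. Therefore $\av{\Theta_{ab}(L)}\to0$ as $R\to\infty$. By $\tau$-invariance the same holds for the other two edges, and Lemma \ref{truncation} gives the first identity.

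For the entropy, let $\nu$ be a Radon measure on $\Ci\setminus\{a,b,c\}$ which dominates the differentials of all the sides, and write $\dd G=\dot G\,\nu$. Let $\phi(u)=u\log|u|$. On each of the three arcs, two of the $\dot G_i$ are non-positive and the third is minus their sum. So the entropy density of a triangle is
$$\phi(\dot G_1)+\phi(\dot G_2)+\phi(\dot G_3).$$
An interior edge of the tiling is a side of one upward and one downward triangle, with the same potential. A boundary edge is a side of one upward triangle. Denoting by $\Ent_L$ the integral of the density over $L$, we obtain
$$\Ent_L(W)-\sum_{\text{upward}}\Ent_L(T)+\sum_{\text{downward}}\Ent_L(T)=\theta_{ab}(L)+\theta_{bc}(L)+\theta_{ca}(L),$$
where $\theta_{ab}=\big(\phi(\sum_j\dot P_j)-\sum_j\phi(\dot P_j)\big)\nu$. By homogeneity, this signed measure does not depend on $\nu$ or on $c$. It satisfies $\theta_{ba}=-\theta_{ab}$, and $|\theta_{ab}|\le(\log n)|\dd W_{ab}|$ because the $\dot P_j$ all have the same sign. As before, $\theta_{ab}(K_R(t))$ has mean zero and differs from $\theta_{ab}(L)$ by $O(R^{-\alpha})$. The second identity follows by dominated convergence.
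\end{proof}

\section{Subdivisions associated to Hitchin representations}

Let $\rho\in\Hn$ and $1\le k\le d-1$. By Lemma \ref{potential}, the functions
$$f^k_V(y)=D(ky+V),\qquad\deg V=d-k,$$
form a subdivision $f^k(\rho)$ of order $d-k$. Its current is $\omega^k_\rho$. If $\rho$ is the $d$-Fuchsian representation of $\Sigma$, then every $p_Z$ is a projective map for $\Sigma$, and \eqref{telescope} gives
\begin{equation}\label{fuchsian}
\omega^k_\rho=k(d-k)\,\omega_\Sigma.
\end{equation}

The contragredient $\rho^*$ is also Hitchin, and its flag curve is formed by the annihilators of the $\xi^j$. We equip it with the dual bases, taken in reverse order. Its determinant function $D^*$ then satisfies
\begin{equation}\label{dual}
D^*((d-k)y+ka)=D(ky+(d-k)a)\qquad(y\ne a).
\end{equation}
So $f^{d-k}(\rho^*)$ is a subdivision of order $k$ with the same large triangle as $f^k(\rho)$. The aim of this section is to compare the entropies of these two subdivisions.

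\subsection{A dilogarithm identity}

The upward triangles of $f^k$ and the downward triangles of $f^{k-1}$ are indexed by the same divisors.

\begin{lemma}\label{dilog}
Let $Z$ be a divisor of degree $d-k-1$ supported in $\{a,b,c\}$. If $T$ is the corresponding upward triangle of $f^k(\rho)$ and $T'$ is the corresponding downward triangle of $f^{k-1}(\rho)$, then
$$\Ent(T)-\Ent(T')=\pi^2.$$
When $k=1$, this holds with $\Ent(T')=0$.
\end{lemma}

\begin{proof}
Let $(X,Y)$ and $(X',Y')$ be the corners of $T$ and $T'$ over $\arc{c,a}$, with entropies $E$ and $E'$. When $k=1$, we use the constant functions $f^0_V=D(V)$, so that $X'=Y'=0$. By cyclic symmetry, it suffices to prove that $E-E'=\pi^2/3$.

For $Z'$ of degree $d-2$, let $q_{Z'}$ be the map $p_{Z'}$ written in the coordinate where $c,a,b$ are sent to $0,1,\infty$. The function $q(y)=q_{Z+(k-1)y}(y)$ is continuous on $[c,a]$. It satisfies $q(c)=0$, $q(a)=1$, and $0<q<1$ in between.

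If $x$ precedes $y$ in $\arc{c,a}$ and $q_j=q_{Z+jx+(k-1-j)y}$, then \eqref{telescope} gives
$$X(y)-X(x)=\sum_j\log\frac{1-q_j(x)}{1-q_j(y)},\qquad Y(x)-Y(y)=\sum_j\log\frac{q_j(y)}{q_j(x)}.$$
All the terms are positive. By Cauchy's mean value theorem, the ratio of the two $j$-th terms is $\theta_j/(1-\theta_j)$ for some $\theta_j$ between $q_j(x)$ and $q_j(y)$. As $y\to x$, $\theta_j$ tends to $q(x)$, locally uniformly in $x$. We deduce the equality of measures
\begin{equation}\label{ratio}
(1-q)\,\dd X=-q\,\dd Y.
\end{equation}

On the other hand, \eqref{beta} with $Z'=Z+(k-1)y$ shows that the sides of $T$ and $T'$ satisfy
\begin{align*}
(G_1-G_1')(y)&=\beta_{Z'}(a,b;y,c)=\log(1-q(y)),\\
(G_2-G_2')(y)&=\beta_{Z'}(b,c;y,a)=-\log q(y).
\end{align*}
So $q$ is locally of bounded variation, and
$$\dd X-\dd X'=\frac{\dd q}{1-q},\qquad\dd Y-\dd Y'=-\frac{\dd q}q.$$
Hence $(X',Y')$ also satisfies \eqref{ratio}. By the equality case of \eqref{gibbs},
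$$E=\int\big(-\log q\;\dd X+\log(1-q)\,\dd Y\big),$$
and the same formula holds for $E'$, with the same $q$. Both are finite, so
$$E-E'=-\int_0^1\left(\frac{\log q}{1-q}+\frac{\log(1-q)}q\right)\dd q=\frac{\pi^2}3.\qedhere$$
\end{proof}

\subsection{Duality for the entropies}

\begin{proposition}\label{duality}
If $\rho\in\Hn$ and $1\le k\le d-1$, then
$$\frac{d-k}d\,\EE\big(f^k(\rho)\big)+\frac kd\,\EE\big(f^{d-k}(\rho^*)\big)=k(d-k).$$
\end{proposition}

\begin{proof}
Let $\pi^2E_k^+$ and $\pi^2E_k^-$ be the mean total entropies of the upward and downward triangles of $f^k(\rho)$. Write the mean entropy of its large triangle as $\pi^2\big(k(d-k)+\epsilon_k(\rho)\big)$. Proposition \ref{additive} and Lemma \ref{dilog} give
$$E_k^+-E_k^-=k(d-k)+\epsilon_k,\qquad E_k^+-E_{k-1}^-=\binom{d-k+1}2,$$
with $E_0^-=0$. By induction,
$$E_k^+=k\binom{d-k+1}2-\sum_{j<k}\epsilon_j,\qquad E_k^-=k\binom{d-k}2-\sum_{j\le k}\epsilon_j.$$
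The subdivision $f^{d-1}$ has no downward triangle, so $E^-_{d-1}=0$ and $\sum_{j=1}^{d-1}\epsilon_j=0$. Therefore
$$(d-k)\,\EE\big(f^k(\rho)\big)=E_k^++E_k^-=k(d-k)^2-\sum_{j<k}\epsilon_j(\rho)+\sum_{j>k}\epsilon_j(\rho).$$
By \eqref{dual}, $\epsilon_j(\rho^*)=\epsilon_{d-j}(\rho)$. The same formula, applied to $\rho^*$ and $d-k$, thus reads
$$k\,\EE\big(f^{d-k}(\rho^*)\big)=k^2(d-k)-\sum_{j>k}\epsilon_j(\rho)+\sum_{j<k}\epsilon_j(\rho).$$
We add the last two equations and divide by $d$.
\end{proof}

One of the two entropies is therefore at least $k(d-k)$.

\begin{corollary}\label{choice}
If $\rho\in\Hn$ and $1\le k\le d-1$, there is a subdivision $f$, of some order $n$, such that $f_{na}(y)=D(ky+(d-k)a)$ for $y\neq a$ and $\EE(f)\ge k(d-k)$.
\end{corollary}

\section{Volume rigidity}

We can now prove Theorem \ref{general}. Theorem \ref{main} is the case of a single summand with $k=1$. In the equality case we will use the following result, where $\lambda_1>\cdots>\lambda_d$ denote the moduli of the eigenvalues.

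\begin{theorem}{\rm (Potrie--Sambarino \cite[Cor. 1.4]{PS})}\label{PS}
Let $\rho\in\Hn$ and
$$L(\gamma)=\sum_{i=1}^{d-1}c_i\log\frac{\lambda_i(\rho(\gamma))}{\lambda_{i+1}(\rho(\gamma))},$$
with all $c_i>0$. The exponential growth rate of the number of conjugacy classes with $L(\gamma)\le s$ is at most $1/\sum c_i$, and equality holds only if $\rho$ is $d$-Fuchsian.
\end{theorem}

\subsection{The inequality}

Let $\Lambda=\sum_jr_jk_j(d_j-k_j)$. For each $j$, Corollary \ref{choice} provides a subdivision $f^{(j)}$ for $(\rho_j,k_j)$ and a subdivision $\bar f^{(j)}$ for $(\rho_j,d_j-k_j)$. Both have entropy at least $k_j(d_j-k_j)$. Refine all of them to a common order $n$, and let
$$f=\sum_j\frac{r_j}2\big(f^{(j)}+\bar f^{(j)}\big).$$
Then $f$ is symmetric, $\omega_f=\frac12(\omega+\iota_*\omega)$, and $\EE(f)\ge\Lambda$ by \eqref{super}.

We apply Proposition \ref{isoperimetric}, with $\lambda=\Lambda/n$, to each of the $n^2$ small triangles of $f$. Together with Propositions \ref{mean area} and \ref{additive}, this gives
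\begin{align*}
i(\omega,\omega)=i(\omega_f,\omega_f)&=2|\chi(S)|\Big\langle\sum_{T\text{ small}}\Area(T)\Big\rangle\\
&\ge2|\chi(S)|\Big(\pi^2\Lambda\,\EE(f)-\frac{\pi^2\Lambda^2}2\Big)\\
&\ge\pi^2|\chi(S)|\,\Lambda^2.
\end{align*}

\subsection{The case of equality}

If all the $\rho_j$ come from the same hyperbolic structure, equality follows from \eqref{fuchsian} and \eqref{bon}.

Conversely, suppose that equality holds. Then, for almost every $t$, all the small triangles of $f$ are round of scale $\Lambda/n$. Adjacent ones share a side, so they all have the same coordinate. Summing along the three edges, we see that $W$ is round of scale $\Lambda$.

Let $p_{ab}=p_{ba}$ be the coordinate of $W_{ab}$ at scale $\Lambda$. We have shown that $p_{ab}=p_{bc}=p_{ca}$ for almost every triple. The increments of $W_{ab}$ are continuous, so this holds for every triple, and $p=p_{ab}$ is independent of $a$ and $b$. The increments are also $\Gamma$-invariant, so $p$ conjugates $\Gamma$ into $\PSL(2,\R)$. The image acts properly and cocompactly on triples, so it is the holonomy of a hyperbolic structure $\Sigma$. By construction, $\omega_f=\Lambda\,\omega_\Sigma$.

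Each $\omega^{k_j}_{\rho_j}$ is then absolutely continuous with respect to $\omega_\Sigma$. By ergodicity, it equals $\Lambda_j\omega_\Sigma$ for some $\Lambda_j>0$. The inequality for a single summand gives $\Lambda_j\ge k_j(d_j-k_j)$, while $\sum r_j\Lambda_j=\Lambda$. Dropping the index $j$, we conclude that
$$\omega^k_\rho=k(d-k)\,\omega_\Sigma.$$

Let $\gamma\in\Gamma$ be non-trivial, with attracting and repelling fixed points $\gamma_+$ and $\gamma_-$, and let $y\in\arc{\gamma_-,\gamma_+}$. Evaluating both currents on $[y,\gamma y]\times[\gamma_+,\gamma_-]$ gives
$$\log\frac{\lambda_1\cdots\lambda_k}{\lambda_{d-k+1}\cdots\lambda_d}(\rho(\gamma))=k(d-k)\,\ell_\Sigma(\gamma),$$
where $\ell_\Sigma$ is the hyperbolic length. The left side has the form considered in Theorem \ref{PS}, with $c_i=\min\{i,d-i,k,d-k\}$ and $\sum c_i=k(d-k)$. The right side has growth rate $1/(k(d-k))$. So $\rho$ is the $d$-Fuchsian representation of some hyperbolic structure. By \eqref{fuchsian}, this structure has the same current as $\Sigma$, so it is $\Sigma$. This completes the proof of Theorem \ref{general}.\qed

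\medskip\noindent
{\bf Remark:} With two summands and $d_1=d_2=2$, Theorem \ref{general} recovers the inequality $i(\omega_\Sigma,\omega_{\Sigma'})\ge\pi^2|\chi(S)|$ of \cite{bonahon}. In higher dimensions the diagonal terms may exceed their Fuchsian values, and the theorem does not give the sharp bound for the cross term alone. We leave this open.

\medskip\noindent
{\bf Question:} {\em Does $i(\omega_\rho,\omega_\eta)\ge(d-1)^2\pi^2|\chi(S)|$ hold for all $\rho,\eta\in\Hn$?}

\end{document}
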